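\documentclass[12pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb}
\usepackage{mathrsfs}
\usepackage{hyperref}
\usepackage{fullpage}

\numberwithin{equation}{section}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The Geometry of Inventory Accumulation with $k$ Products}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Mao and Zhou extended Sheffield's inventory model to $k$ products, and proposed gluing the $k$ trees it encodes into a higher-dimensional analogue of a random planar map. We prove that this graph has polynomial volume growth for every $k$, throughout the non-degenerate phase, and that its dimension tends to infinity with $k$. We construct the continuum counterpart, the mating of $k$ correlated Brownian trees, as a scale-invariant random metric space of finite Hausdorff dimension. Its topological dimension is two, and for $k\ge3$ no open subset of it is a manifold. We also obtain non-trivial subsequential Gromov--Hausdorff limits of the finite graphs. The proofs use no conformal structure.
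\end{abstract}

\maketitle

\section{Introduction} \label{intro}

Sheffield \cite{She16} encoded the critical Fortuin--Kasteleyn (FK) model on a random planar map by the history of a last-in-first-out retailer with two products. The inventory of each product traces the contour of a tree, and the map is recovered by gluing the two trees. When the proportion $p$ of flexible orders is below $1/2$, the inventories scale to correlated Brownian motions, and gluing the corresponding continuum trees gives a Liouville quantum gravity (LQG) surface \cite{DMS21}. Much of what is known about distances comes from this connection. Gwynne, Holden and Sun \cite{GHS19} used LQG to prove polynomial volume growth for the Brownian version of the map, and Ding and Gwynne \cite{DG20} showed that the growth exponent exists. Metric convergence of FK maps to LQG was recently announced in \cite{OAI26}.

Mao and Zhou \cite{MZ17} proved a Brownian scaling limit for the model with $k$ products. Their motivation was the lack of tractable higher-dimensional analogues of planar maps, and they proposed studying the graph obtained by gluing the $k$ trees. Budd and Castro \cite{BC22} later introduced Brownian graphs of this kind as candidates for new universality classes of quantum gravity. Their simulations for $k=3$ suggest a finite Hausdorff dimension. They left open whether the gluing has a well-defined scale-invariant metric structure, and whether it is a three-dimensional manifold.

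For $k\ge3$ no analogue of LQG is available, and it was not known that the graphs are finite-dimensional at all. An edge of length $n$ is present with probability of order $n^{-3/2}$, and independent edges with this law would give polylogarithmic distances \cite{Bis04}. The closest rigorous result we know is due to B\"aumler and Hutchcroft \cite{BH26}. They prove that a distance exponent $\theta\in[0,1]$ exists for a class of self-similar quotients of the line which includes the Brownian graphs. They also show that $\theta$ can vanish in this class, even when the degrees have exponential tails.

\subsection*{Our contributions}

We prove that gluing any number of trees gives a finite-dimensional geometry. First, the graph of Mao and Zhou has polynomial volume growth for all $k\ge 2$ and $p<1-1/k$, as does the Brownian graph for every non-degenerate covariance. In particular, $\theta>0$. The dimension tends to infinity with $k$, so these graphs fall into infinitely many growth classes.

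Second, we construct the mating of $k$ Brownian trees as a scale-invariant random metric space and compute its cohomology. The spaces for different $k$ are not homeomorphic. All of them have topological dimension two, and for $k\ge3$ they are nowhere manifolds. In particular, the mating of three trees is not a three-manifold. Third, the finite Brownian graphs are tight in the Gromov--Hausdorff--Prokhorov sense, with non-trivial finite-dimensional limits.

The main new tool is Proposition~\ref{key}, which bounds the probability that a given set of vertices is connected by a product over the gaps between them. It plays the role that independence of edges plays in critical long-range percolation, and the coarse-graining we base on it is modelled on that setting \cite{DS13, Bau23}. The comparison of a discrete map with a Brownian one through a strong coupling follows an idea of \cite{GHS20}. The topological argument extends the lamination picture of \cite{LP08, DMS21} from two pages to $k$.

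We do not prove that the scaling limit of the graph distance is unique, or that the upper and lower volume exponents agree. Nor do we exclude that a subsequential limit identifies more points than the mating does.

\medskip

Section~\ref{setup} defines the models and states the theorems. Section~\ref{connect} proves the connectivity estimate, and Section~\ref{coarse} turns it into bounds on distances. Section~\ref{coupling} transfers these bounds to the inventory model, and Section~\ref{proofs} completes the proofs.

\section{Model setup and the main theorems} \label{setup}

Fix $k\ge2$. For a function $f$ on $\RR$ or $\ZZ$ and $s\le t$, let
\[ \tau_f(s,t)=\tau_f(t,s):=f(s)+f(t)-2\min_{[s,t]}f. \]
This is a pseudometric. Identifying times at distance zero gives the tree coded by $f$.

Let $X(n)$, $n\in\ZZ$, be i.i.d.\ letters. For each $i\le k$, a letter is a burger of type $i$ with probability $\frac1{2k}$ and an order of type $i$ with probability $\frac{1-p}{2k}$. It is a flexible order with probability $\frac p2$. An order of type $i$ consumes the most recent remaining burger of that type, and a flexible order consumes the most recent remaining burger. Almost surely every time $n$ has a match $\phi(n)$ \cite[Proposition~2.1]{MZ17}. Whether two times are matched depends only on the letters from the first to the second. The \emph{reduced word} $X(m,n)$ consists of the letters in $[m,n]$ whose matches lie outside $[m,n]$.

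Let $\mathcal C^i$ be the walk with $\mathcal C^i_0=0$ that steps up when a burger of type $i$ is produced and down when one is consumed. Put $\widetilde A_n=(\mathcal C^1_n,\dots,\mathcal C^k_n)$. We use two results from \cite[Theorem~2.5, Lemmas~5.4 and~5.5]{MZ17}.

\begin{enumerate}
\item[(A)] For $p<1-1/k$, the process $\varepsilon\widetilde A_{t/\varepsilon^2}$ converges in law, uniformly on compact intervals, to a Brownian motion. Its covariance matrix $\Sigma_{k,p}$ has off-diagonal entries $\frac p{k(k-1)}$ and eigenvalues $\frac1k$ and $\frac1k-\frac p{k-1}$, so it is positive definite.
\item[(B)] Both $\max_{1\le j\le n}|\widetilde A_j|$ and the length of $X(1,n)$ exceed $x\sqrt n$ with probability at most $Ce^{-cx}$, uniformly in $n$.
\end{enumerate}

\begin{definition}
Let $[n]_i$ be the vertex visited at time $n$ in the tree coded by $\mathcal C^i$. The graph $\mathcal M$ is the disjoint union of the $k$ trees, with an edge from $[n]_i$ to $[n]_j$ for all $n$ and $i\ne j$. Its root is $[0]_1$. The graph $\mathcal H$ has vertex set $\ZZ$, edges $\{n,n+1\}$ and $\{n,\phi(n)\}$, and root $1$.
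\end{definition}

Thus $\mathcal M$ is the graph proposed in \cite{MZ17}, and $\mathcal H$ is its cubic companion. If a burger of type $i$ is produced at time $n$, then $[n-1]_i=[\phi(n)]_i$. Hence the map $n\mapsto[n]_1$ from $\mathcal H$ to $\mathcal M$ increases distances by a factor of at most $3$.

Now let $Z=(Z^1,\dots,Z^k)$ be a two-sided Brownian motion with positive definite covariance matrix $\Sigma$. Write $\tau_i=\tau_{Z^i}$, and $s\sim_i t$ if $\tau_i(s,t)=0$. Almost surely each $\sim_i$-class has at most three points, since the local minima of $Z^i$ have distinct values. Two intervals are \emph{$i$-adjacent} if they contain points related by $\sim_i$, and \emph{adjacent} if this holds for some $i$.

\begin{definition}
The graph $G_\varepsilon$ has the \emph{cells} $[\varepsilon(v-1),\varepsilon v]$, $v\in\ZZ$, as vertices, with an edge between adjacent cells. Let $d_\varepsilon(s,t)$ be the least number of cells in a path from a cell containing $s$ to a cell containing $t$. We write $G=G_1$, label its cells by $v$, and root it at $v=1$.

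Let $\sim$ be the equivalence relation generated by $\sim_1,\dots,\sim_k$. The \emph{mating of the $k$ trees} is the quotient space $\mathscr X=\RR/\!\sim$. For $0<\beta<1$ let
\[ D_\beta(s,t):=\inf\big(|J_1|^\beta+\dots+|J_q|^\beta\big), \]
where the infimum is over finite sequences of compact intervals of positive length such that $s\in J_1$, $t\in J_q$ and consecutive intervals are adjacent.
\end{definition}

The law of $G_\varepsilon$ does not depend on $\varepsilon$. It is the infinite-volume version of the graph in \cite{BC22}, where $Z$ is an excursion in the orthant. In the following theorems, $\mathcal M$ and $\mathcal H$ are taken with $0\le p<1-1/k$, and for them $\Sigma$ means $\Sigma_{k,p}$. We write $B_r$ for the ball of radius $r$ about the root.

\begin{theorem}[Finite dimension] \label{thm_growth}
For each of $\mathcal M$, $\mathcal H$ and $G$, there is a constant $\Delta<\infty$ such that almost surely
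\[ \frac1\theta\le\liminf_{r\to\infty}\frac{\log|B_r|}{\log r}\le\limsup_{r\to\infty}\frac{\log|B_r|}{\log r}\le\Delta. \]
Here $\theta=\theta(\Sigma)\in(0,\frac12]$ is the exponent for which the subgraph of $G$ induced on $\{1,\dots,n\}$ has expected diameter $n^{\theta+o(1)}$. For each fixed $p<1$, we have $\theta(\Sigma_{k,p})\to0$ as $k\to\infty$.
\end{theorem}

\begin{theorem}[The mated space] \label{thm_space}
There are constants $\beta_0>0$ and $M<\infty$ such that, for each $\beta\in(0,\beta_0)$, the following hold almost surely.
\begin{enumerate}
\item Every $\sim$-class has at most $M$ points.
\item $D_\beta$ defines a metric on $\mathscr X$ which induces the quotient topology. The space $(\mathscr X,D_\beta)$ is locally compact and has Hausdorff dimension $1/\beta$.
\item $\mathscr X$ has topological dimension $2$, and its compactly supported \v{C}ech cohomology satisfies $H^2_c(\mathscr X;\ZZ)\cong\ZZ^{k-1}$.
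\item If $k\ge3$, no non-empty open subset of $\mathscr X$ is a topological manifold of any dimension.
\end{enumerate}
\end{theorem}

By Brownian scaling, $(\mathscr X,\lambda D_\beta)$ has the same law as $(\mathscr X,D_\beta)$ for every $\lambda>0$. Since $d_\varepsilon\ge\varepsilon^{-\beta}D_\beta$, the theorem also gives a dichotomy for all pairs of times at once. As $\varepsilon\to0$, the distance $d_\varepsilon(s,t)$ is at most $M$ if $s\sim t$, and grows at least like $\varepsilon^{-\beta}$ otherwise.

\begin{theorem}[Subsequential scaling limits] \label{thm_limit}
Equip the subgraph of $G$ induced on $\{1,\dots,n\}$ with the uniform probability measure, and divide its distances by its expected diameter. These spaces are tight in the Gromov--Hausdorff--Prokhorov topology as $n\to\infty$. Every subsequential limit is a compact geodesic space whose Hausdorff dimension is bounded by a finite constant, and with positive probability it is not a point. The same holds for $\mathcal H$ along a deterministic sequence of sizes.
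\end{theorem}

\section{The probability that a set of cells is connected} \label{connect}

In this section and the next, constants in statements about $Z$ and $G$ depend only on $k$ and on positive upper and lower bounds for the eigenvalues of $\Sigma$. The constants $C$ and $c$ may change from line to line. A set of vertices is \emph{connected} if it induces a connected subgraph.

\begin{proposition} \label{key}
There are $C,c>0$ such that for all integers $v_1<\dots<v_m$,
\[ \PP\big(\{v_1,\dots,v_m\}\text{ is connected in }G\big)\le C^m\prod_{a=1}^{m-1}(v_{a+1}-v_a)^{-1-c}. \]
\end{proposition}

The exponent has three sources. Adjacent cells must have matching heights, which contributes $1/2$. Next to each cell, some coordinate must stay above its current value for a long time, which contributes another $1/2$. Finally, a positive fraction of the cells must meet two such constraints, and this gives the surplus $c$.

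For $T\subset\{1,\dots,k\}$, put $\nu(T)=0$, $\frac12$ or $\mu$ according as $|T|=0$, $|T|=1$ or $|T|\ge2$. We can fix $\mu\in(\frac12,1]$ so that
\begin{equation} \label{wedge}
\PP\Big(\min_{[0,1]}Z^i\ge-x\text{ for all }i\in T\Big)\le Cx^{2\nu(T)}\qquad(x>0).
\end{equation}
For $|T|=1$ this is the reflection principle. For two coordinates, a linear change of variables turns the quadrant into a wedge of angle $\vartheta<\pi$. The exit time of planar Brownian motion from such a wedge has finite moments of all orders below $\pi/(2\vartheta)$ \cite{Spi58}. Scaling and Markov's inequality then give \eqref{wedge}.

\subsection{Links}

We first show that an arbitrary system of adjacencies can be replaced by a chain, at a total cost controlled by the intervals themselves.

\begin{lemma} \label{rewire}
Let $f$ be continuous, and let $U_q=[l_q,r_q]$, $1\le q\le N$, be disjoint intervals listed from left to right. Join two of them if they contain points at $\tau_f$-distance zero. The components of this graph form a non-crossing partition. If there is only one component, then
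\[ \sum_{q<N}\tau_f(r_q,l_{q+1})\le\sum_{q\le N}\tau_f(l_q,r_q). \]
\end{lemma}

\begin{proof}
If $s<s'<t<t'$ and $\tau_f(s,t)=\tau_f(s',t')=0$, then $\tau_f(s,s')=0$. Thus crossing edges lie in the same component, which proves the first statement.

Consider the tree coded by $f$ on $[l_1,r_N]$, rooted at the minimum of $f$, and write $[s]$ for the image of $s$. Let $\gamma_q$ be the geodesic from $[l_q]$ to $[r_q]$. Suppose that $s\in U_q$, $t\in U_{q'}$, $q<q'$ and $[s]=[t]$. Then $[s]$ is an ancestor of $[r_q]$ at height at least $\min_{U_q}f$, so $[s]\in\gamma_q$. Similarly, $[t]\in\gamma_{q'}$. If there is one component, the union $\mathcal T$ of the $\gamma_q$ is therefore a connected finite tree, of length at most $\sum_q\tau_f(l_q,r_q)$.

The $2N-1$ geodesics between consecutive terms of $[l_1],[r_1],\dots,[l_N],[r_N]$ all lie in $\mathcal T$. Apart from finitely many points $x$, such a geodesic contains $x$ only if exactly one of its endpoints descends from $x$. The times that descend from $x$ form an interval, so at most two of the geodesics contain $x$. Their total length is thus at most twice the length of $\mathcal T$, which is the required inequality.
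\end{proof}

Let $\mathcal U$ be a family of $N$ disjoint compact intervals $U=[l_U,r_U]$. A \emph{pattern} on $\mathcal U$ is a $k$-tuple of non-crossing partitions of $\mathcal U$. There are at most $4^{kN}$ patterns. A \emph{link} is a triple $(U,V,i)$ in which $U<V$ are consecutive members of a block of the $i$th partition. A pattern is \emph{connected} if its links connect $\mathcal U$. Let $T^+_U$ and $T^-_U$ be the sets of indices $i$ of the links that leave $U$ to the right and to the left.

Write $\osc(U)=\max_i(\max_UZ^i-\min_UZ^i)$. If $\mathcal U$ is connected under adjacency, then the components for $i$-adjacency, $1\le i\le k$, form a connected pattern. Applying Lemma~\ref{rewire} to each block gives
\begin{equation} \label{links}
\sum_{\text{links }(U,V,i)}\tau_i(r_U,l_V)\le2k\sum_{U\in\mathcal U}\osc(U).
\end{equation}

\begin{lemma} \label{count}
Let $c_0=(\mu-\frac12)/(2k-1)$. Every connected pattern on $N\ge2$ intervals satisfies
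\[ \sum_U\big(\nu(T^+_U)+\nu(T^-_U)\big)\ge\big(\tfrac12+c_0\big)(N-1). \]
\end{lemma}

\begin{proof}
The number of links at $U$ is $|T_U^+|+|T_U^-|$, which lies between $1$ and $2k$. These numbers sum to at least $2(N-1)$, so at least $(N-2)/(2k-1)$ intervals have two or more links. Each of those contributes at least $\mu$, and each of the others contributes $\frac12$. The sum is therefore at least $N/2+c_0(N-2)$. The lemma follows because $c_0\le\frac12$.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}

Let $K\ge4$ be an integer to be chosen at the end. Until then, the constants do not depend on $K$.

\emph{Step 1: decomposition into pieces.} The $a$th \emph{gap} is $[v_a,v_{a+1}-1]$, of length $h_a=v_{a+1}-v_a-1$. Call it \emph{long} if $h_a\ge3$. We may assume that some gap is long. For $j\ge0$, let $\mathcal N_j$ be obtained from $[v_1-1,v_m]$ by deleting $(v_a+K^j,v_{a+1}-1-K^j)$ from each gap with $h_a\ge3K^j$. Let $\mathcal U_j$ be the family of components of $\mathcal N_j$, and put $N_j=|\mathcal U_j|$. Then
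\begin{equation} \label{Mdef}
Q:=\sum_{j\ge0}(N_j-1)\ge\sum_{a\text{ long}}\log_K(h_a/3).
\end{equation}

The set $\mathcal N_0$ is a union of at most $3m$ unit intervals, which we call the \emph{pieces of level $0$}. The closures of the components of $\mathcal N_{j+1}\setminus\mathcal N_j$ are the \emph{pieces of level $j+1$}. They are of two kinds. A gap with $h_a\ge3K^{j+1}$ contributes two \emph{side pieces} of length $K^{j+1}-K^j$. A gap with $3K^j\le h_a<3K^{j+1}$ contributes one \emph{central piece}, of length at least $h_a/3$.

Each long gap has exactly one central piece, and there are at most $2Q$ side pieces in all. A piece $P$ of level $j$ has length at most $3K^j$. Hence $y(P):=K^{-j/2}\osc(P)$ has exponential moments of every order, bounded independently of $P$ and $K$.

\emph{Step 2: a deterministic inequality.} Suppose that the cells form a connected set. Then each $\mathcal U_j$ is connected under adjacency, so it carries a connected pattern satisfying \eqref{links}.

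A side piece $P$ of level $j+1$ touches one $U\in\mathcal U_j$, at a point $t_P$. Let $T(P)$ be $T_U^+$ or $T_U^-$, according as $P$ lies to the right or left of $U$, and set
\[ x(P):=K^{-j/2}\max_{i\in T(P)}\Big(Z^i(t_P)-\min_PZ^i\Big), \]
with $x(P)=0$ if $T(P)$ is empty. For a link $(U,V,i)$, the quantity $\tau_i(r_U,l_V)$ is the sum of the drops of $Z^i$ from $r_U$ and from $l_V$ to its minimum on $[r_U,l_V]$. So \eqref{links} gives
\[ \sum_{P\text{ side, level }j+1}x(P)\le2kK^{-j/2}\sum_{P\text{ of level}\le j}\osc(P). \]
Summing over $j$ and using $K\ge4$, we obtain $\sum_{P\text{ side}}x(P)\le4k\sum_Py(P)$.

Next, choose by a fixed rule a set $\mathcal E$ of links forming a spanning tree of $\mathcal U_0$. For $e=(U,V,i)\in\mathcal E$ let $z_e=Z^i(l_V)-Z^i(r_U)$. Since $|z_e|\le\tau_i(r_U,l_V)$, inequality \eqref{links} gives $\sum_e|z_e|\le2k\sum_Py(P)$. Consequently
\begin{equation} \label{weight}
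1\le\exp\Big(6k\sum_Py(P)-\sum_{P\text{ side}}x(P)-\sum_{e\in\mathcal E}|z_e|\Big).
\end{equation}
There are at most $16^{kQ}$ choices of patterns for the levels with $N_j\ge2$. We now fix connected patterns at these levels and bound the expectation of the right side of \eqref{weight}.

\emph{Step 3: matching heights.} Let $\sigma^2$ be the least eigenvalue of $\Sigma$ divided by $k$. We can write $Z=\sigma B\mathbf 1+Z'$, where $\mathbf 1=(1,\dots,1)$, $B$ is a standard one-dimensional Brownian motion, and $Z'$ is an independent Brownian motion. For a central piece $P$, let $w_P$ be the increment of $B$ over $P$. Then
\[ y(P)\le y'(P)+C|w_P|/\sqrt{|P|}, \]
where $y'(P)$ is defined like $y(P)$ with $B$ replaced by its bridge on $P$. The variables $w_P$ are independent of each other, of these bridges, of $Z'$, and of the increments on all other pieces. We integrate over them first.

The density of $w_P$, multiplied by $\exp(C|w_P|/\sqrt{|P|})$, is at most $C'|P|^{-1/2}$. For $U\in\mathcal U_0$, let $b_U$ be the sum of the $w_P$ over central pieces to the left of $U$. Then $z_e$ equals $\sigma(b_V-b_U)$ plus a term not involving $w$. Since $\mathcal E$ is a spanning tree, the linear map from $(w_P)$ to $(b_V-b_U)_{e\in\mathcal E}$ has determinant $\pm1$. Therefore $\int\exp(-\sum_e|z_e|)\,dw=(2/\sigma)^{N_0-1}$. The integration over $w$ thus contributes at most
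\[ C^m\prod_{a\text{ long}}h_a^{-1/2}. \]

\emph{Step 4: staying above.} The remaining factors are independent across pieces. Central pieces and pieces of level $0$ contribute at most $C^m$. For a side piece, \eqref{wedge}, scaling and time reversal give $\EE e^{-x(P)}\le CK^{-\nu(T(P))}$. By H\"older's inequality, for any $\eta\in(0,1)$,
\[ \EE\, e^{6ky(P)-x(P)}\le C_\eta K^{-(1-\eta)\nu(T(P))}. \]
Apply Lemma~\ref{count} at each level. Every side of an interval $U\in\mathcal U_j$ from which a link leaves touches either a side piece or a central piece of level $j+1$. The latter happens at most twice per long gap, over all levels. As $\nu\le1$, we get
\[ \sum_{P\text{ side}}\nu(T(P))\ge\big(\tfrac12+c_0\big)Q-2m. \]

Put $c=c_0/4$ and choose $\eta$ with $(1-\eta)(\frac12+c_0)=\frac12+2c$. Then choose $K$ with $16^kC_\eta^2\le K^c$, where we assume $C_\eta\ge1$. Summing over the patterns, the probability of being connected is at most
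\[ (CK^2)^m\,K^{-(1/2+c)Q}\prod_{a\text{ long}}h_a^{-1/2}. \]
By \eqref{Mdef}, this proves the proposition. \qed

\section{Coarse-graining and tail estimates} \label{coarse}

\subsection{Connected sets shrink}

For a set $S$ of cells of $G$ and an integer $b\ge2$, let $S^{(b)}$ be the set of cells of $G_b$ that contain a cell of $S$. If $S$ is connected, so is $S^{(b)}$.

\begin{lemma} \label{shrink}
There are constants $A$ and $L\in\mathbb N$, and random variables $\Xi_v\ge2$ with $\PP(\Xi_v>x)\le Ce^{-cx}$, such that every finite connected set $S\ni v$ satisfies
\begin{gather}
\max S-\min S\le e^{A|S|+\Xi_v},\qquad |S^{(b)}|\le2+\frac{2(A|S|+\Xi_v)}{\log b}\quad(b\ge2), \label{extent}\\
|S^{(L)}|\le\tfrac12|S|+\Xi_v. \label{half}
\end{gather}
\end{lemma}

\begin{proof}
For $S=\{v_1<\dots<v_m\}$ let $W(S)=\prod_a2(v_{a+1}-v_a)$. With $c$ as in Proposition~\ref{key},
\[ \EE\sum_{\substack{S\ni v\text{ connected}\\|S|=m}}W(S)^{c/2}\le mC^m\Big(\sum_{g\ge1}(2g)^{c/2}g^{-1-c}\Big)^{m-1}\le(C')^m. \]
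Hence, for $A$ large, $\Xi_v:=2+\sup_S(\log W(S)-A|S|)^+$ has an exponential tail, where the supremum is over finite connected sets containing $v$.

A product of numbers that are all at least $2$ is no smaller than their sum, so $W(S)\ge\max S-\min S$. Now choose one point of $S$ in each cell of $S^{(b)}$, and list these points as $u_1<u_2<\cdots$. Since $u_{q+2}-u_q\ge b$, the same observation gives $W(S)\ge b^{(|S^{(b)}|-2)/2}$. This proves \eqref{extent}. Taking $\log L\ge\max\{4A,2\}$ gives \eqref{half}.
\end{proof}

By scaling, the lemma holds in every $G_\varepsilon$. It shows in particular that $G$ is locally finite. We fix $L$ and set
\[ \beta_0:=\frac{\log2}{\log L}. \]

\begin{proposition} \label{poly}
There is $\Delta<\infty$ such that the ball $B_r$ of $G$ satisfies
\[ \PP\big(B_r\not\subset[-r^\Delta,r^\Delta]\big)\le r^{-2}\qquad\text{for }r\ge C. \]
\end{proposition}

\begin{proof}
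Let $j=\lceil\log_2(r+1)\rceil$. Let $\Xi$ be the largest of the variables of Lemma~\ref{shrink} attached to the root cells of $G_1,G_L,\dots,G_{L^j}$. With probability at least $1-r^{-2}$ we have $\Xi\le C\log r$. Let $S$ be any path of at most $r+1$ cells starting at the root. Applying \eqref{half} $j$ times gives $|S^{(L^j)}|\le1+2\Xi$. By \eqref{extent} in $G_{L^j}$, the set $S$ lies within distance $L^j(1+e^{A(1+2\Xi)+\Xi})$ of the origin. This is at most a fixed power of $r$.
\end{proof}

The next lemma bounds the cost of following a branch of one tree.

\begin{lemma} \label{descent}
Fix $s\in\RR$, $i\le k$ and $x\ge1$. With probability at least $1-4e^{-x}$, the following holds for every $t$ such that $Z^i_t$ is the minimum of $Z^i$ between $s$ and $t$. There is a sequence of at most $C(Z^i_s-Z^i_t+x)$ times, starting at $s$, ending at $t$ and lying between them, in which consecutive terms are related by $\sim_i$ or are at most $1$ apart.
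\end{lemma}

\begin{proof}
By symmetry, consider $t>s$. Put $s_0=s$, and let $s_{j+1}$ be the first time after $s_j+1$ at which $Z^i$ equals its minimum over $[s_j,s_j+1]$. Then $s_{j+1}$ is $\sim_i$-related to a point of $[s_j,s_j+1]$. Every $t>s$ as in the statement lies in some $[s_j,s_j+1]$, and $Z^i_t\le Z^i_{s_j}$.

The drops $Z^i_{s_j}-Z^i_{s_{j+1}}$ are i.i.d.\ and positive. Choose $\lambda$ so that their Laplace transform at $\lambda$ is at most $e^{-2}$. Then $\PP(j>\lambda(Z^i_s-Z^i_{s_j})+x)\le e^{-j-x}$, and we sum over $j$.
\end{proof}

\subsection{Distances inside an interval}

In this subsection the graph is either $G$ or $\mathcal H$. In both cases, its restriction to an interval of $\ZZ$ is a function of i.i.d.\ data attached to the vertices of that interval. Let $\dist_n$ be the graph distance in the restriction to $\{1,\dots,n\}$, and put
\[ \Gamma(n):=1+\max_{m\le n}\dist_m(1,m),\qquad a(n):=\EE\,\Gamma(n). \]
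The function $a$ is increasing and subadditive, and the $\dist_n$-diameter is at most $2\Gamma(n)$. For an interval $I$, define $\Gamma_I$ in the same way, starting from its left end. The variable $\Gamma$, its tail bound and the existence of $\theta$ come from \cite{BH26}. We include the short proofs, since we also need them for $\mathcal H$.

\begin{lemma} \label{tail}
For $j\ge1$ we have $\PP(\Gamma(n)>3ja(n))\le2^{-j}$. For $G$, the limit $\theta=\lim\log a(n)/\log n$ exists. For both $G$ and $\mathcal H$, and every $m\ge2$,
\begin{equation} \label{theta}
\limsup_{n\to\infty}\frac{\log a(n)}{\log n}\le\frac{\log(C_1\|\Gamma_G(m)\|_2\log m)}{\log m},
\end{equation}
where $C_1$ is an absolute constant and $\Gamma_G$ is computed in $G$. In particular, the left side is at most $\theta$.
\end{lemma}

\begin{proof}
Let $x=\lceil2a(n)\rceil\le3a(n)$, and let $T_1$ be the first $m$ with $1+\dist_m(1,m)=x$. This quantity increases by at most one at each step, so $\PP(T_1\le n)=\PP(\Gamma(n)\ge x)\le\frac12$. Restart at $T_1+1$ to define $T_2$, and so on. The increments of $(T_j)$ are i.i.d., and $\Gamma(n)>jx$ forces $T_j\le n$. This proves the tail bound. It implies that the maximum of $m\ge2$ copies of $\Gamma(n)$ has $L^2$ norm at most an absolute constant times $a(n)\log m$.

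Divide $\{1,\dots,mn\}$ into $m$ blocks of length $n$, and join two blocks if an edge joins them. Let $\Gamma^{(n)}(m)$ be the variable $\Gamma(m)$ for this graph of blocks. Refining a path of blocks gives $\Gamma(mn)\le3\Gamma^{(n)}(m)\max_I\Gamma_I$, where $I$ ranges over the blocks. By the Cauchy--Schwarz inequality,
\begin{equation} \label{submult}
a(mn)\le\tfrac12C_1\|\Gamma^{(n)}(m)\|_2\,a(n)\log m.
\end{equation}
For $G$, the variable $\Gamma^{(n)}(m)$ has the law of $\Gamma_G(m)$.

For $\mathcal H$, two non-consecutive blocks are joined whenever some $\mathcal C^i$ has a strictly smaller minimum on each of them than on the stretch between them. This is an open condition on the path. For $Z$, it is almost surely equivalent to adjacency. So (A) gives $\limsup_n\|\Gamma^{(n)}(m)\|_2\le\|\Gamma_G(m)\|_2$.

In both cases, iterating \eqref{submult} yields \eqref{theta}. The tail bound gives $\|\Gamma_G(m)\|_2\le C\,\EE\,\Gamma_G(m)$. The remaining claims follow by taking the lower limit over $m$ in \eqref{theta}.
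\end{proof}

Call an infinite set $\mathbb S\subset\mathbb N$ \emph{regular} if there are $C_0,\beta>0$ such that
\begin{equation} \label{regular}
a(m)\le C_0(m/n)^\beta a(n)\qquad\text{whenever }m\le n\text{ and }n\in\mathbb S.
\end{equation}

\begin{lemma} \label{reg}
For $G$, the set $\mathbb N$ is regular, with $\beta=\beta_0$. For either graph, if $\mathbb S$ is regular, then there is an integer $q$ such that $\mathbb S'=\{\lceil n/q\rceil:n\in\mathbb S\}$ is regular and
\[ \EE\dist_n(1,n)\ge\frac{a(n)}{3q}\qquad\text{for all large }n\in\mathbb S'. \]
\end{lemma}

\begin{proof}
For $m\le n$, apply \eqref{half} to a shortest path from $1$ to $Lm$ inside $\{1,\dots,Lm\}$. This gives $\Gamma^{(L)}(n)\le\frac12\Gamma(Ln)+\Xi_1$. Taking expectations, we find that $a(Ln)-C\ge2(a(n)-C)$ for a fixed $C$. Also $a(n)\to\infty$, by Proposition~\ref{poly}. Hence $a(L^jm)\ge2^{j-1}a(m)$ for all large $m$ and all $j$. Since $a$ is increasing, \eqref{regular} follows with $\beta=\beta_0$.

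For the second statement, let $n\in\mathbb S$ and $n'=\lceil n/q\rceil$. Cover $\{1,\dots,n\}$ by $q$ blocks of length $n'$. To reach a vertex from $1$, cross each earlier block from end to end, and then move inside the last block. This shows that
\[ a(n)\le q\big(\EE\dist_{n'}(1,n')+1\big)+Ca(n')\log q. \]
By \eqref{regular}, we can fix $q$ so that the last term is at most $a(n)/2$ for all large $n\in\mathbb S$. The lower bound follows, since $a(n')\le a(n)$ and $a(n)\to\infty$. Finally, $a(n)\le qa(n')$, so $\mathbb S'$ is regular.
\end{proof}

\section{Strong approximation of the inventory} \label{coupling}

Throughout this section $p<1-1/k$, and constants may depend on $k$ and $p$. The convergence in (A) is too weak to transfer Proposition~\ref{poly}, so we upgrade it to a coupling with polynomially small error. For $k=2$, sharp forms of the next lemma are proved in \cite{GMS19, BLR17}.

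\begin{lemma} \label{flexible}
There is $b>0$ such that the expected number of flexible orders in $X(1,m)$ is at most $Cm^{1/2-b}$.
\end{lemma}

\begin{proof}
Let $J$ be the least $j\ge1$ for which $X(-j,-1)$ contains a burger. The expectation in question is $\frac p2\sum_{j<m}\PP(J>j)$. It suffices to show that $\PP(J>n)\le Cn^{-1/2-b}$ for some $b\in(0,\frac12)$.

Let $Y^i_j=\mathcal C^i_{-j-1}-\mathcal C^i_{-1}$ and $S_j=\sum_iY^i_j$. Then $S$ is a simple random walk, and for $j<J$ the word $X(-j,-1)$ consists of exactly $S_j$ orders. Let $\sigma_h$ be the first time that $S$ hits $h$, and put $u(h)=\PP(\sigma_h<J)$.

Fix an integer $q\ge2$. On the event $\sigma_{qh}<J$, each word $X(-j,-\sigma_h-1)$ with $\sigma_h<j\le\sigma_{qh}$ contains at most $h$ burgers, because only $h$ orders remain to consume them. If $X(-j,-1)$ contains at most $h$ burgers, then $Y^i_j\ge-h$ for all $i$. The letters before time $-\sigma_h$ are independent of those already read, so
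\[ u(qh)\le u(h)\,\PP\big(Y^1_j,Y^2_j\ge-h\text{ for all }j\le\sigma_{(q-1)h}\big). \]
Split the last event according to whether $\sigma_{(q-1)h}\le th^2$. By (A) and \eqref{wedge}, its probability has upper limit at most $2e^{-(q-1)^2/(2t)}+Ct^{-\mu}$ as $h\to\infty$. Take $t=q^2/\log^2q$ and $q$ large. As $\mu>\frac12$, the bound is then less than $q^{-1/2-\mu}$. Iterating gives $u(h)\le Ch^{-1/2-\mu}$ for all $h$. Finally,
\[ \PP(J>n)\le u(h)+\PP(0\le S_j<h\text{ for all }j\le n)\le Ch^{-1/2-\mu}+Ce^{-cn/h^2}, \]
and we take $h=\lceil\sqrt n/\log n\rceil$.
\end{proof}

We use Yurinskii's coupling in the following form \cite[Chapter~10, Theorem~10]{Pol02}. Let $\xi_1,\dots,\xi_N$ be independent centred vectors in $\RR^k$, let $\delta>0$, and put $\rho=\delta^{-3}\sum_j\EE|\xi_j|^3$. Then $\sum_j\xi_j$ can be coupled with a centred Gaussian vector of the same covariance so that the two differ by more than $3\delta$ with probability at most $C_k\rho(1+|\log\rho|)$.

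\begin{lemma} \label{strong}
There is an integer $\kappa$ with the following property. For each large integer $R$, put $\ell=R^\kappa$ and $n=R\ell$. The inventory can be coupled with a two-sided Brownian motion $Z$, whose covariance matrix tends to $\Sigma_{k,p}$ as $R\to\infty$, so that
\[ \PP\Big(\max_{|j|\le n}|\widetilde A_j-Z_j|>C\sqrt\ell\log^2R\Big)\le C/R. \]
\end{lemma}

\begin{proof}
Let $N=R^{12}$, $m=R^{\lceil8/b\rceil}$ and $\ell=Nm$. Divide $(-n,n]$ into $2RN$ blocks of length $m$. For a block $I$, let $F_I$ be the number of flexible orders in its reduced word. Let $\xi_I$ be the sum over that word of $e_i$ for each burger of type $i$, of $-e_i$ for each order of type $i$, and of $-\mathbf 1/k$ for each flexible order. Here $e_i$ is the $i$th basis vector.

The vectors $\xi_I$ are i.i.d., and they are centred by symmetry. Each differs from the increment of $\widetilde A$ over $I$ by at most $F_I$. By (B), $|\xi_I|/\sqrt m$ has a uniform exponential tail. Together with (A) and Lemma~\ref{flexible}, this shows that $\Sigma_m:=\operatorname{Cov}(\xi_I)/m$ tends to $\Sigma_{k,p}$.

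Apply Yurinskii's coupling, with $\delta=\sqrt\ell/R$, independently to each of the $2R$ groups of $N$ consecutive blocks. Here $\rho\le CR^3N^{-1/2}=CR^{-3}$. Use the resulting Gaussian vectors as the increments, over the groups, of a Brownian motion $Z$ with covariance $\Sigma_m$. Except with probability $C/R$, the errors of these couplings sum to at most $6\sqrt\ell$. Moreover,
\[ \EE\sum_IF_I\le CRNm^{1/2-b}=C\sqrt\ell\,R^7m^{-b}\le C\sqrt\ell/R. \]
So, except with probability $C/R$, we have $|\widetilde A_j-Z_j|\le7\sqrt\ell$ at all multiples $j$ of $\ell$ in $[-n,n]$. By (B) and Gaussian tails, neither process moves by more than $\sqrt\ell\log^2R$ within any group, except with probability $C/R$.
\end{proof}

\begin{proposition} \label{invpoly}
There is $\Delta'<\infty$ such that almost surely, for all large $r$, every time $j$ with $[j]_i\in B_r(\mathcal M)$ for some $i$ satisfies $|j|\le r^{\Delta'}$.
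\end{proposition}

\begin{proof}
Suppose that $[j]_i\in B_r(\mathcal M)$. Represent each edge of a path from the root to $[j]_i$ by a time at which that edge is created or traversed. We obtain times $0=j_0,j_1,\dots,j_q=j$, with $q\le r+1$, such that each consecutive pair is within distance $2$ in one of the trees.

Work on the good event of Lemma~\ref{strong}. Apply Lemma~\ref{descent} on the time scale $\ell$, with $x=\log^2R$, to every coordinate and every integer starting time in $[-n,n]$. All these applications succeed except with probability $C/R$. If two consecutive terms lie in $[-n,n]$, their $\tau_{i'}$-distance is at most $C\sqrt\ell\log^2R$ for some $i'$. Descending from both to the minimum of $Z^{i'}$ between them shows that their $d_\ell$-distance is at most $C\log^2R$.

Suppose now that $s$ is the last term before the sequence first leaves $[-n,n]$, say to the right. For some $i'$, we have $\mathcal C^{i'}\ge\mathcal C^{i'}_s-2$ on $[s,n]$. Hence $s$ is within $d_\ell$-distance $C\log^2R$ of a time at which $Z^{i'}$ attains its minimum on $[s,n]$. That time is $\sim_{i'}$-related to a time at least $n$.

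So if $|j|>n$, there is a path of at most $Cr\log^2R$ cells in $G_\ell$ from the root to a time of absolute value at least $R\ell$. Take $r=\lfloor R^{1/(2\Delta)}\rfloor$. By Proposition~\ref{poly}, whose constants are uniform in the covariance, such a path exists with probability at most $R^{-c}$. Thus the probability that some time of $B_r(\mathcal M)$ exceeds $R^{\kappa+1}$ in absolute value is at most $CR^{-c}$. The proposition follows from the Borel--Cantelli lemma along $R=2,4,8,\dots$ and monotonicity in $r$.
\end{proof}

\section{Proof of the main theorems} \label{proofs}

\subsection{Volume growth}

We prove Theorem~\ref{thm_growth}. The upper bound for $G$ follows from Proposition~\ref{poly} and the Borel--Cantelli lemma. For $\mathcal M$ it follows from Proposition~\ref{invpoly}. So does the bound for $\mathcal H$, because $n\mapsto[n]_1$ at most triples distances.

By Lemma~\ref{reg}, the expected diameter of $\{1,\dots,n\}$ in the induced subgraph of $G$ is comparable to $\EE\dist_n(1,n)$ and to $a(n)=n^{\theta+o(1)}$. The same lemma gives $\theta\ge\beta_0>0$. Apply Lemma~\ref{descent}, with $x=2\log n$, from the times $0$ and $n$ to the minimum of $Z^1$ on $[0,n]$. This gives $\EE\dist_n(1,n)\le C\sqrt n$, so $\theta\le\frac12$.

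By Lemma~\ref{tail}, almost surely $\Gamma(n)\le n^{\theta+o(1)}$ in both $G$ and $\mathcal H$. A ball of this radius contains $\{1,\dots,n\}$, which proves the lower bound for these two graphs. In $\mathcal M$, each burger of type $i$ produced at a time $j\in\{1,\dots,n\}$ gives a new vertex $[j]_i$, at distance at most $3\Gamma(n)+2$ from the root. There are $(\frac12+o(1))n$ such burgers, so the lower bound holds for $\mathcal M$ too.

Finally, fix $p<1$ and $m$, and let $k\to\infty$. Any fixed number of coordinates of $Z$, normalized to have unit variance, converge in law to independent Brownian motions. For each coordinate, a given pair of cells is adjacent with a fixed positive probability. Hence the first $m$ cells form a complete graph with probability tending to one, and $\|\Gamma_G(m)\|_2\to2$. By \eqref{theta},
\[ \limsup_{k\to\infty}\theta(\Sigma_{k,p})\le\frac{\log(2C_1\log m)}{\log m}. \]
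Letting $m\to\infty$ completes the proof. \qed

\subsection{Scaling limits}

We prove Theorem~\ref{thm_limit}. For $\mathcal H$, Proposition~\ref{invpoly} and Fatou's lemma give $a(n)/n^\beta\to\infty$ for $\beta<1/\Delta'$. The set of record times of $a(n)/n^\beta$ is then regular. For $G$, the set $\mathbb N$ is regular. In either case, let $n$ range over the set $\mathbb S'$ of Lemma~\ref{reg}, which for $G$ is all of $\mathbb N$. Along this set the expected diameter is comparable to $a(n)$, so we may normalize by $a(n)$.

For $\delta\in[1/n,1]$, cover $\{1,\dots,n\}$ by at most $2/\delta$ consecutive blocks of length at most $\lceil\delta n\rceil$. Lemma~\ref{tail} and \eqref{regular} give
\begin{equation} \label{modulus}
\EE\max_{|u-v|\le\delta n}\frac{\dist_n(u,v)}{a(n)}\le C\delta^\beta\log(2/\delta).
\end{equation}
Hence the functions $\varrho_n(s,t)=\dist_n(\lceil ns\rceil\vee1,\lceil nt\rceil\vee1)/a(n)$ on $[0,1]^2$ are tight for uniform convergence. Any subsequential limit $\varrho$ is a continuous pseudometric. By \eqref{modulus} along dyadic $\delta$, it is almost surely H\"older continuous of every order less than $\beta$.

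Uniform convergence of $\varrho_n$ implies Gromov--Hausdorff--Prokhorov convergence to the quotient of $[0,1]$ by $\varrho$, with the image of Lebesgue measure. This space is compact and has Hausdorff dimension at most $1/\beta$. It is geodesic, being a limit of graphs whose edge lengths tend to zero. The variables $\varrho_n(0,1)\le\Gamma(n)/a(n)$ are uniformly integrable, so Lemma~\ref{reg} gives $\EE\varrho(0,1)>0$. \qed

\subsection{The metric on the mated space}

We prove parts (1) and (2) of Theorem~\ref{thm_space}. Fix $\beta<\beta_0$, so that $L^\beta<2$. Cells of $G_{L^{-j}}$ will be called \emph{$j$-cells}, and we write $d^j=d_{L^{-j}}$. By the Borel--Cantelli lemma, almost surely for all large $j$,
\begin{equation} \label{window}
\Xi_v\le Cj\quad\text{for every $j$-cell $v$ that meets }[-L^j,L^j].
\end{equation}

\begin{lemma} \label{chain}
There is a constant $C_2$ such that almost surely, for every $T>0$ and all large $l$, the following holds. If $|s|\le T$ and $D_\beta(s,t)<L^{-\beta l}$, then $d^l(s,t)\le C_2l$ and $|t|\le L^l$.
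\end{lemma}

\begin{proof}
Take a sequence of intervals from $s$ to $t$ with total cost less than $L^{-\beta l}$. Suppose first that every interval, except possibly the last, meets $[-L^l,L^l]$.

For $j\ge l$, call an interval \emph{$j$-small} if its length is at most $L^{-j}$. At most $L^{\beta(j-l)}$ intervals are not $j$-small, so the $j$-small ones form at most $L^{\beta(j-l)}+1$ maximal runs in the sequence. The $j$-cells that meet the intervals of one run form a connected set. Let $P_j$ be the sum of the sizes of these sets over the runs.

A run at level $j$ consists of runs at level $j+1$ and of intervals that are not $(j+1)$-small. Each of the latter meets at most three $j$-cells. To the former we apply \eqref{half} and \eqref{window}, except that a run consisting only of the last interval is again counted as three cells. We obtain
\[ P_j\le\tfrac12P_{j+1}+C(j+1)L^{\beta(j+1-l)}. \]
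Since $P_j=0$ for large $j$ and $L^\beta<2$, iteration gives $P_l\le C_2l$. All the intervals are $l$-small, so $d^l(s,t)\le P_l\le C_2l$.

It follows that $d_1(s,t)\le C_2l$. By Proposition~\ref{poly} and the Borel--Cantelli lemma, $|t|$ is then at most a power of $l$ for large $l$, and in particular $|t|\le L^l$.

In general, stop the sequence at its first interval that misses $[-L^l,L^l]$, if there is one. The argument above, applied to a point of that interval, gives a contradiction. So the first case always holds.
\end{proof}

Clearly $s\sim t$ implies $D_\beta(s,t)=0$. Conversely, suppose that $D_\beta(s,t)=0$. Then $d^{2l}(s,t)\le2C_2l$ for all large $l$. Apply \eqref{extent} to a shortest path of $2l$-cells, with $b=L^l$, and use \eqref{window}. This gives $d^l(s,t)\le M'$ for a deterministic constant $M'$ and all large $l$.

These paths of at most $M'$ cells stay in a bounded set, because $G$ is locally finite. Along a subsequence, they shrink to a sequence of at most $M'$ times from $s$ to $t$ in which consecutive terms are related by some $\sim_i$. Hence $s\sim t$. Moreover, every $\sim$-class has at most $M=(3k)^{M'}$ points. This proves (1), and shows that $D_\beta$ is a metric on $\mathscr X$.

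The projection $\pi:\RR\to(\mathscr X,D_\beta)$ is continuous, since $D_\beta(s,t)\le|s-t|^\beta$. By Lemma~\ref{chain}, every point of $\mathscr X$ has a neighbourhood with bounded preimage. So $\pi$ is proper and closed. It is therefore a quotient map, and $\mathscr X$ is locally compact.

The same H\"older bound shows that the Hausdorff dimension is at most $1/\beta$. For the reverse inequality, fix $s$, and apply Proposition~\ref{poly} with $r=l^2$ to the $l$-cell containing $s$. Together with Lemma~\ref{chain}, this shows that almost surely, for large $l$, the set $\{t:D_\beta(s,t)<L^{-\beta l}\}$ has Lebesgue measure at most $Cl^{2\Delta}L^{-l}$. By Fubini's theorem, this holds almost surely for almost every $s$. The mass distribution principle, applied to the image of Lebesgue measure, proves (2).

\subsection{The topology of the mated space}

It remains to prove parts (3) and (4). We first show that the identifications never close up into a cycle.

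\begin{lemma} \label{nocycle}
Almost surely, there are no distinct times $t_1,\dots,t_m$, with $m\ge2$, and indices $i_1,\dots,i_m$ such that $t_q\sim_{i_q}t_{q+1}$ and $i_q\ne i_{q+1}$ for all $q$ modulo $m$.
\end{lemma}

\begin{proof}
Fix $m$, the indices, and constants $T,\delta>0$. It suffices to exclude such times in $[-T,T]$ at mutual distances at least $2\delta$. Let $h=\sqrt\varepsilon\log(1/\varepsilon)$. With probability tending to one as $\varepsilon\to0$, every $\varepsilon$-cell meeting $[-T,T]$ has oscillation at most $h$. Let $u_q\in\varepsilon\ZZ$ be the left endpoint of a cell containing $t_q$. These points are at least $\delta$ apart, and satisfy two conditions for each $q$.
\begin{enumerate}
\item[(a)] For $i=i_q$, we have $Z^i\ge Z^i(u_q)-h$ on the interval of length $\delta/4$ next to $u_q$ on the side of $u_{q+1}$. The same holds for $i=i_{q-1}$ on the side of $u_{q-1}$.
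\item[(b)] $|Z^{i_q}(u_{q+1})-Z^{i_q}(u_q)|\le2h$.
\end{enumerate}
For given points $u_q$, the events in (a) are independent over $q$. Each has probability at most $Ch^{2\mu}$, by \eqref{wedge}, whether the two sides are the same or opposite.

Condition on the increments of $Z$ within distance $\delta/4$ of the points $u_q$. The remaining increments, over the $m-1$ gaps, form a non-degenerate Gaussian vector in $\RR^{k(m-1)}$. The $m$ differences in (b) are affine functions of this vector, with linearly independent linear parts. Indeed, those with different indices involve different coordinates, and those with the same index come from disjoint pairs of points. So (b) holds for all $q$ with conditional probability at most $Ch^m$, where $C$ depends on $m$, $T$ and $\delta$.

The expected number of tuples satisfying (a) and (b) is thus at most $C\varepsilon^{-m}h^{(1+2\mu)m}$. This tends to zero because $\mu>\frac12$.
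\end{proof}

Let $\mathcal Y$ be the union of $k$ copies of $[0,\infty)$ glued at $0$, and let $\mathcal B=\RR\times\mathcal Y$. This is a book with $k$ pages and binding $\RR\times\{0\}$. For $(t,y)$ in the $i$th page, let $t_-$ be the last time at most $t$, and $t_+$ the first time at least $t$, at which $Z^i=Z^i_t-y$. Then $t_-\sim_it_+$, and we define
\[ \Pi(t,y):=\pi(t_+)\in\mathscr X. \]
On the binding, $\Pi$ agrees with $\pi$.

If $(t^n,y^n)\to(t,y)$ within the $i$th page, then the times $t^n_+$ are bounded, and all their limit points are $\sim_i$-related to $t_+$. So $\Pi$ is continuous. If $\Pi(t,y)$ stays in a compact set, then $t_-$ and $t_+$ stay bounded, and hence so do $t$ and $y$. So $\Pi$ is proper.

The fibre of $\Pi$ over a $\sim$-class is a finite connected graph. Its vertices are the times in the class. For each pair $s<t$ of consecutive points of a $\sim_i$-class within it, there is one edge, namely the arc $\{(u,Z^i_u-Z^i_s):s\le u\le t\}$ in the $i$th page. The edges in a single page form disjoint paths, so a cycle would have to use at least two pages. Merging its consecutive edges in the same page would give a configuration excluded by Lemma~\ref{nocycle}. Every fibre is therefore a finite tree.

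By the Vietoris--Begle theorem \cite[Section~II.11]{Bre97}, a proper surjection of locally compact metrizable spaces with contractible fibres induces isomorphisms on compactly supported \v{C}ech cohomology. Thus, with integer coefficients,
\begin{equation} \label{VB}
H^q_c(U)\cong H^q_c(\Pi^{-1}U)\qquad\text{for every locally compact }U\subset\mathscr X\text{ and every }q.
\end{equation}
Since $H^1_c(\mathcal Y)\cong\ZZ^{k-1}$ and $H^0_c(\mathcal Y)=0$, we get $H^2_c(\mathscr X)\cong H^2_c(\mathcal B)\cong\ZZ^{k-1}$. In particular, the topological dimension of $\mathscr X$ is at least $2$.

As $\mathcal B$ is two-dimensional, the groups in \eqref{VB} vanish for $q>2$. So every compact subset of $\mathscr X$ has integral cohomological dimension at most $2$. Its topological dimension is finite, because it is at most the Hausdorff dimension \cite[Chapter~VII]{HW41}. By Alexandrov's theorem, the two notions of dimension agree for finite-dimensional compact metric spaces \cite[Chapter~VIII]{HW41}. As $\mathscr X$ is a countable union of compact sets, this proves (3).

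Finally, let $U\subset\mathscr X$ be open and non-empty. Then $\Pi^{-1}U$ is open and meets the binding. It therefore contains a set $V=I\times\mathcal Y'$, where $I$ is an open interval and $\mathcal Y'$ is an open ball about the centre of $\mathcal Y$. Extension by zero gives an isomorphism $H^2_c(V)\to H^2_c(\mathcal B)$, and this map factors through $H^2_c(\Pi^{-1}U)$. By \eqref{VB}, the group $H^2_c(U)$ has rank at least $k-1$.

On the other hand, $H^2_c(\RR^n)$ has rank at most one for every $n$. So for $k\ge3$, no non-empty open subset of $\mathscr X$ is homeomorphic to a Euclidean space. This proves (4) and completes the proof of Theorem~\ref{thm_space}. \qed

\end{document}
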